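\documentclass{article}
\usepackage[a4paper, total={6in, 8in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}

\title{Perturbed lattices below Beck's bound in Erd\H{o}s's disc problem.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the problem, raised by Erd\H{o}s, of placing infinitely many points in the plane so that every disc of radius $r$ contains nearly $\pi r^2$ of them. Since the work of Beck in 1987, the best possible error over the discs of radius at most $r$ has been known to lie between $\sqrt r$ and $\sqrt{r\log r}$. We prove that the upper bound is not the answer to Erd\H{o}s's question. In every dimension $d\ge2$, we construct one set, an arbitrarily small perturbation of the integer lattice, whose error in the balls of radius $r$ is $o(r^{(d-1)/2}\sqrt{\log r})$, uniformly in the center. The gain is a power of the iterated logarithm $\log^* r$, and it extends to smooth convex bodies with positive curvature. For an arbitrary convex body, we show that one set achieves Beck's bound at all scales at once.
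\end{abstract}

\section{Introduction}

\subsection{Motivation and related works}

Perturbed lattices are a basic source of point sets with small density fluctuations, both in the study of hyperuniformity~\cite{TS} and in discrepancy theory~\cite{BC,Mat}. The present paper is concerned with their fluctuations in the worst case, over all positions of a large window. It is motivated by a question of Erd\H{o}s~\cite{Erd} (see also~\cite[Problem 989]{Blo}): given an infinite set in the plane, how fast must the largest difference between $\pi r^2$ and the number of its points in a disc of radius $r$ grow?

Specifically, let $d\ge2$, let $K\subset\R^d$ be a convex body containing the origin in its interior, and let $\Lambda\subset\R^d$ be locally finite. We study the growth, as $r\to\infty$, of
\[
\Delta_\Lambda(r):=\sup_{x\in\R^d,\ O\in SO(d)}\Big|\#\big(\Lambda\cap(x+rOK)\big)-r^d|K|\Big|.
\]
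Erd\H{o}s's question is the case of the unit disc. Note that the center ranges over the whole space and that the same set has to serve for all radii.

Following earlier work of Schmidt~\cite{Sch}, Beck~\cite{Beck} determined the exponent of $r$ by proving that, for large $R$,
\begin{equation}\label{eq:beck}
cR^{\frac{d-1}2}\ \le\ \inf_\Lambda\ \sup_{r\le R}\Delta_\Lambda(r)\ \le\ CR^{\frac{d-1}2}\sqrt{\log R}.
\end{equation}
For discs, the lower bound is also due to Montgomery~\cite{Mon}. It comes from an estimate in quadratic mean, and in that sense it is attained by the lattice~\cite{Ken} and by its small independent perturbations~\cite{CT,BBT}. The upper bound comes from jittered sampling: one picks a random point in each unit cell of a cube of side comparable to $R$, and repeats the pattern periodically. The factor $\sqrt{\log R}$ is the price of a union bound.

The set obtained in this way depends on $R$, and the two obvious ways of removing this dependence do not work. If the points are independent in all the cells of $\R^d$, then somewhere all the points near the boundary of a window fall inside it, and $\Delta_\Lambda(r)$ has order $r^{d-1}$. If the pattern is periodic, one faces a Gauss circle problem at radii larger than the period, and even an error $O(r^{(d-1)/2+\varepsilon})$ is not known. To our knowledge, no set with $\Delta_\Lambda(r)=o(r^{(d-1)/2}\sqrt{\log r})$ was known for balls, and we have not found a published proof of the corresponding $O(\cdot)$ bound for a single set. Theorem~\ref{thm:main} provides both.

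\smallskip
Our arguments combine two families of techniques. The first is Fourier analytic. For independently perturbed lattices, the Poisson summation formula expresses the mean and the variance of a linear statistic as sums over frequencies~\cite{CT,Yak,Mas}. We apply it to arrays of laws that are periodic instead of identically distributed, together with Kendall's estimate~\cite{Ken}. The second comes from combinatorial discrepancy. We use a random walk on fractional signs, in the spirit of~\cite{LM}, with the covariance matrices of Bansal, Dadush and Garg~\cite{BDG} and Bansal and Garg~\cite{BG}. It moves orthogonally to the gradients of exponential potentials, as in Levy, Ramadas and Rothvoss~\cite{LRR}, and it discards a constraint once few variables are left in it, as in Beck and Fiala~\cite{BF}. What we add is to run this walk in many short steps of increasing period, with one potential for each location and each scale.

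Section~\ref{sec:summary} states the results, Section~\ref{sec:ideas} explains the strategy and Section~\ref{sec:notations} fixes the notations. Section~\ref{sec:states} introduces the periodic arrays of laws on which the walk takes place. Section~\ref{sec:step} analyzes one step of the construction, and Section~\ref{sec:bounds} iterates it to obtain the point sets. Section~\ref{sec:stat} extends the main bound to a stationary point process. The Fourier estimates are proved in Section~\ref{sec:poisson}, and Appendix~\ref{app:cov} contains a proof of the lemma that provides the covariance of the walk.

\subsection{Summary of the results}\label{sec:summary}

We say that $K$ is \emph{curved} if
\begin{equation}\label{eq:curved}
\big|\mathcal F[\mathbf 1_K](\xi)\big|\le C|\xi|^{-\frac{d+1}2}\qquad\text{for all }\xi\ne0 .
\end{equation}
This holds for balls and, more generally, when $\partial K$ is smooth with positive Gaussian curvature~\cite{Hla,Her}. We denote by $\log^* r$ the number of times the logarithm has to be applied to $r$ to get a number at most $1$. The following statement gathers Theorems~\ref{thm:curved}, \ref{thm:general} and~\ref{thm:stat}.

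\begin{theorem}\label{thm:main}
Let $d\ge2$ and let $K\subset\R^d$ be a convex body containing the origin in its interior.
\begin{enumerate}
\item\label{i:curved} If $K$ is curved, then for every $\varepsilon>0$ there is a set $\Lambda=\{n+\xi_n\mid n\in\Z^d\}$, with $|\xi_n|\le\varepsilon$ for all $n$, such that for every $0<\eta<1/(2d)$ and some $C_\eta<\infty$,
\begin{equation}\label{eq:main}
\Delta_\Lambda(r)\le C_\eta\,\frac{r^{\frac{d-1}2}\sqrt{\log r}}{(\log^* r)^{\eta}}\qquad\text{for all }r\ge2 .
\end{equation}
\item\label{i:general} With no assumption on the boundary of $K$, there is a set $\Lambda=\{n+\xi_n\mid n\in\Z^d\}$, with $\xi_n\in[0,1]^d$, such that
\[
\Delta_\Lambda(r)\le C\,r^{\frac{d-1}2}\sqrt{\log r}\qquad\text{for all }r\ge2 .
\]
\item\label{i:stat} If $K$ is curved, there is a simple point process of unit intensity, invariant under translations and rotations, that satisfies~\eqref{eq:main} almost surely, with deterministic constants.
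\end{enumerate}
\end{theorem}

In the setting of Erd\H{o}s, point~\ref{i:curved} gives a uniformly discrete set $\Lambda\subset\R^2$ such that
\[
\sup_{x\in\R^2}\big|\#(\Lambda\cap B(x,r))-\pi r^2\big|=o\big(\sqrt{r\log r}\big)\qquad\text{as }r\to\infty .
\]
Hence the upper bound in~\eqref{eq:beck} is not sharp for discs, and it can be beaten at all scales by the same set. Point~\ref{i:general} uses only the combinatorial half of the proof. Point~\ref{i:stat} provides a hyperuniform point process whose number fluctuations are bounded almost surely, and not only in variance.

\begin{remark}
We do not determine the exact order of growth in Erd\H{o}s's problem, which remains between $r^{(d-1)/2}$ and the right-hand side of~\eqref{eq:main}. The function $\log^*$ appears because each period in our construction is exponential in the previous one. We have no reason to think that it reflects the truth.
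\end{remark}

\subsection{Main ideas of the proofs}\label{sec:ideas}

If each point is random within a box of side $2^{-m}$, the number of points in a ball of radius $r$ has variance of order $2^{-m}r^{d-1}$. To gain on Beck's bound, the perturbations should therefore look, at large scales, like a periodic pattern plus a random part of vanishing size. We obtain them by fixing their binary digits gradually. In Section~\ref{sec:states}, each site of $\Z^d$ carries a probability law on its cell. At step $j$, these laws are modified by a small increment of period $\ell_j$, where $\ell_j$ grows very fast.

Consider a window of size $r\in(\ell_j,\ell_{j+1}]$. Its discrepancy is the sum of three terms, each treated in a different way.

The steps before $j$ produce a measure of period $\ell_{j-1}$. This period is smaller than a small power of $\log r$, so Kendall's estimate shows that the corresponding term is negligible (Lemma~\ref{lem:mean}).

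Step $j$ is the critical one. Its period is too large for the previous argument, and too small for the increments to be independent along the boundary of the window. We bound its variance in the Fourier domain, with a loss that depends on $m$ but on neither the period nor the radius (Lemma~\ref{lem:var}). We then make the step so short that this loss is absorbed. Only one step is critical for a given radius, so the number of steps does not matter.

The steps after $j$ have periods larger than the window. There are infinitely many of them, so their errors cannot simply be added, and there are infinitely many positions of the window, so no union bound is available. In Section~\ref{sec:step} we control them by local potentials, which the walk essentially never increases. Each potential costs one linear constraint, and these constraints are sparse enough for most of the laws to keep concentrating.

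\subsection{General notations}\label{sec:notations}

We write $|y|$ for the Euclidean norm, $|A|$ for the volume or the cardinality of a set, and $\|y\|_K:=\inf\{t>0\mid y\in tK\}$. The Fourier transform is $\mathcal F[g](\xi):=\int g(y)e^{2\pi i\xi\cdot y}dy$, and $\mu(f):=\int f\,d\mu$. The uniform probability measure on a box $R$ is $u_R$. The elements $n$ of $\Z^d$ are called \emph{sites}, and $n+[0,1)^d$ is the \emph{cell} of $n$. We call an object \emph{$\ell$-periodic} if it is invariant under $\ell\Z^d$. For symmetric matrices, $A\preceq B$ means that $B-A$ is positive semi-definite, and $\diag A$ is the diagonal part of $A$. Unless otherwise stated, $C$ denotes a finite constant that depends only on $d$ and $K$ and may change from line to line.

\section{Smoothed counts of periodic arrays of laws}\label{sec:states}

In this section we replace windows by a discrete family of continuous test functions, and point sets by arrays of laws. We then state the two Fourier estimates, and show how to come back to point sets.

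\subsection{Test functions}

For an integer $k\ge1$, called a \emph{level}, we set
\[
L_k:=4^k,\qquad w_k:=L_k^{-\frac{d-1}2}=2^{-(d-1)k}.
\]
We fix a set $\mathcal O_k\subset SO(d)$ with at most $L_k^C$ elements that is $(w_k/L_k)$-dense in operator norm. The family $\cT_k$ consists of the functions
\begin{equation}\label{eq:test}
f(y):=\frac1{w_k}\int_{r-w_k}^r\mathbf 1_{x+tOK}(y)\,dt
=\min\Big\{1,\ \frac{(r-\|O^{-1}(y-x)\|_K)_+}{w_k}\Big\},
\end{equation}
with $x\in w_k\Z^d$, $O\in\mathcal O_k$ and $r\in w_k\Z\cap[L_k/8,2L_k]$. To such a function we attach the shells
\[
S_f(t):=\big\{y\ \big|\ r-t<\|O^{-1}(y-x)\|_K\le r+t\big\},\qquad 0<t\le L_k/16,
\]
whose volume is at most $CtL_k^{d-1}$. We say that a set is \emph{cut} by $f$ if $f$ is neither identically $0$ nor identically $1$ on it. The next lemma collects the elementary properties of these functions.

\begin{lemma}\label{lem:geom}
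There exists $k_0\ge6$, depending only on $K$, such that the following holds for $k>k_0$.
\begin{enumerate}
\item\label{g:count} The family $\cT_k$ is invariant under $\Z^d$ and has at most $L_k^C$ orbits. Its elements have supports of diameter at most $CL_k$.
\item\label{g:cut} Each $f\in\cT_k$ is $(C/w_k)$-Lipschitz. A convex set of diameter at most $t\le\sqrt d$ that is cut by $f$ lies in $S_f(w_k+Ct)$. In particular, $f$ cuts at most $CL_k^{d-1}$ cells.
\item\label{g:sand} If $B=x+rOK$ with $x\in\R^d$, $O\in SO(d)$ and $r\in(L_{k-1},L_k]$, there are $f^\pm\in\cT_k$ with $f^-\le\mathbf 1_B\le f^+$ and $\int(f^+-f^-)\le CL_k^{(d-1)/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Point~\ref{g:count} follows from the definition, since $1/w_k$ is an integer. The gauge $\|\cdot\|_K$ is Lipschitz, and a convex set cut by $f$ contains a point where $0<f<1$. This gives point~\ref{g:cut}, where we take $k_0$ large enough to have $w_k+C\sqrt d\le L_k/16$.

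For point~\ref{g:sand}, choose $x'\in w_k\Z^d$ and $O'\in\mathcal O_k$ with $|x-x'|\le\sqrt d\,w_k$ and $\|O-O'\|\le w_k/L_k$. The numbers $\|O^{-1}(y-x)\|_K$ and $\|O'^{-1}(y-x')\|_K$ differ by at most $C_1w_k$ whenever one of them is at most $2L_k$, where $C_1=C_1(K)$. Define $f^\pm$ by~\eqref{eq:test} with $x'$, $O'$ and radii $r^\pm\in w_k\Z$ such that $(C_1+1)w_k\le\pm(r^\pm-r)\le(C_1+2)w_k$. These radii are admissible if $k_0$ is large. Then $f^-\le\mathbf 1_B\le f^+$, and $\int(f^+-f^-)\le Cw_kL_k^{d-1}=CL_k^{(d-1)/2}$.
\end{proof}

From now on, all levels are larger than $k_0$.

\subsection{States}

The cells are the \emph{boxes of depth $0$}. A box $R$ of depth $q$ is split, orthogonally to the coordinate axis number $1+(q\bmod d)$, into two half-open halves $R^-$ and $R^+$, which are the boxes of depth $q+1$. Thus a box of depth $q$ has volume $2^{-q}$, and a box of depth $dm$ is a cube of side $2^{-m}$.

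A \emph{state} is a family $X=(R_n,s_n)_{n\in\Z^d}$, where $R_n$ is a box of some depth $q_n$ in the cell of $n$, and $s_n\in(-1,1)$. We associate with it the probability measures
\begin{equation}\label{eq:law}
\mu_n:=\frac{1+s_n}2\,u_{R_n^+}+\frac{1-s_n}2\,u_{R_n^-}=u_{R_n}+s_nh_n,\qquad h_n:=\frac{u_{R_n^+}-u_{R_n^-}}2,
\end{equation}
and their sum $\mu_X:=\sum_n\mu_n$. The state is $\ell$-periodic if $R_{n+z}=R_n+z$ and $s_{n+z}=s_n$ for all $z\in\ell\Z^d$. A state $X'$ \emph{refines} $X$ if $R'_n\subset R_n$ for all $n$.

A site is \emph{$m$-coarse} if $q_n<dm$. For a periodic state, $D_m(X)$ denotes the density of the $m$-coarse sites. It is non-decreasing in $m$, and it cannot increase under refinement. We call $X$ an \emph{$m$-state} if $q_n\le dm$ for all $n$, with $s_n=0$ whenever $q_n=dm$. In that case $X$ is also an $(m+1)$-state, and the density of $\mu_X$ is bounded by $2^{dm}$.

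The two following lemmas are the only places where curvature is used. Their proofs are given in Section~\ref{sec:poisson}. The first one says that a periodic density is well distributed in windows much larger than its period.

\begin{lemma}\label{lem:mean}
Assume that $K$ is curved. Let $\varphi$ be a bounded $\ell$-periodic function with mean $\bar\varphi$. Let $g$ be either a function $f\in\cT_k$ or the indicator function of one of its shells. Then
\[
\Big|\int\varphi g-\bar\varphi\int g\Big|\le C\|\varphi\|_\infty\,\ell^{\frac{d+1}2}L_k^{\frac{d-1}2}.
\]
\end{lemma}

The second one measures the sensitivity of $\mu_X(f)$ to periodic changes of the variables $s_n$. It is essential that the bound does not depend on $\ell$.

\begin{lemma}\label{lem:var}
Assume that $K$ is curved. Let $X$ be an $\ell$-periodic state, $f\in\cT_k$ and $H_n(f):=\sum_{z\in\ell\Z^d}h_{n+z}(f)$. Then, summing over the $m$-coarse sites $n\in\{0,\dots,\ell-1\}^d$,
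\[
\sum_nH_n(f)^2\le C\,2^{(d-1)m}L_k^{d-1}.
\]
\end{lemma}

\subsection{From states to point sets}

We will not be able to make every law concentrate, but only most of them. The next lemma shows that this is enough, because our bounds are invariant under translations.

\begin{lemma}\label{lem:limit}
Let $\sigma\in(0,1]$, $k_1\ge k_0$, and $b_k\ge1$ for $k>k_1$. Let $(X^J)_J$ be periodic states with $R_n\subset n+[0,\sigma]^d$ for all $n$. Assume that $D_m(X^J)\to0$ for every $m$, and that for every $k>k_1$ and all large enough $J$,
\begin{equation}\label{eq:hyp}
\Big|\mu_{X^J}(f)-\int f\Big|\le b_kL_k^{\frac{d-1}2}\qquad\text{for all }f\in\cT_k .
\end{equation}
Then there is a set $\Lambda$ of distinct points $y_n\in n+[0,\sigma]^d$, $n\in\Z^d$, such that $\Delta_\Lambda(r)\le Cb_kL_k^{(d-1)/2}$ for all $k>k_1$ and $r\in(L_{k-1},L_k]$.
\end{lemma}

\begin{proof}
For each $i\ge1$, choose $J\ge i$ with $(2i+1)^dD_i(X^J)<1$. By averaging, some integer translate of $X^J$ has no $i$-coarse site in $[-i,i]^d$. This translate still satisfies~\eqref{eq:hyp}, by the invariance of $\cT_k$. Its laws at the sites of $[-i,i]^d$ have supports of diameter at most $\sqrt d\,2^{-i}$. Along a diagonal subsequence, the law at each site $n$ thus converges weakly to a Dirac mass at a point $y_n\in n+[0,\sigma]^d$. Since the test functions are continuous with compact support, \eqref{eq:hyp} holds for $\sum_n\delta_{y_n}$.

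We may move the points into the interiors of their cubes, by distances whose sum is at most $1$. This makes them distinct, and changes $\sum_nf(y_n)$ by at most $C/w_k=CL_k^{(d-1)/2}$. We conclude with point~\ref{g:sand} of Lemma~\ref{lem:geom}.
\end{proof}

\section{One step of the construction}\label{sec:step}

The aim of this section is Proposition~\ref{prop:step}, which refines a periodic state while keeping all windows under control. We first define the potentials that take care of the windows smaller than the period.

\subsection{Local potentials}

A \emph{$k$-block} is a set of sites $z+\{0,\dots,L_k-1\}^d$ with $z\in L_k\Z^d$. To \emph{open} the level $k$ means to fix a reference state $X^0$, with laws $\mu_n^0$, and a parameter $\theta\in(0,1/8]$. For a $k$-block $Q$ and a state $X$, we then set
\begin{equation}\label{eq:pot}
\Phi_Q(X):=\sum_{f}\sum_{\pm}\exp\Big(\pm\theta\sum_{n\in Q}\big(\mu_n(f)-\mu_n^0(f)\big)+8\theta^2\sum_{n\in Q}\mu_n(f)\big(1-\mu_n(f)\big)\Big).
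\end{equation}
The first sum runs over the functions $f\in\cT_k$ whose support meets a cell of $Q$. There are at most $L_k^C$ of them, by Lemma~\ref{lem:geom}. When the boxes are fixed, $\Phi_Q$ is a smooth function of the variables $s_n$, and its derivatives below are taken in these variables. The second term in the exponent is there to compensate the convexity of the exponential, as the next lemma shows.

\begin{lemma}\label{lem:hess}
Let $U$ be a matrix indexed by a finite set of sites, with $0\preceq U\preceq4\diag U$. Then $\Tr(U\nabla^2\Phi_Q)\le0$ at every state.
\end{lemma}

\begin{proof}
Let $e^\psi$ be one of the terms in~\eqref{eq:pot}. Put $c_n:=h_n(f)$ for $n\in Q$, and $c_n:=0$ otherwise. By~\eqref{eq:law}, the Hessian of $\psi$ is diagonal, and
\[
\partial_n\psi=c_n\big(\pm\theta+8\theta^2(1-2\mu_n(f))\big),\qquad\partial_n^2\psi=-16\theta^2c_n^2 .
\]
Since $8\theta\le1$ and $0\le\mu_n(f)\le1$, we have $|\partial_n\psi|\le2\theta|c_n|$. Therefore
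\[
e^{-\psi}\Tr(U\nabla^2e^\psi)=\nabla\psi\cdot U\nabla\psi+\sum_nU_{nn}\partial_n^2\psi
\le\sum_nU_{nn}\big(4(\partial_n\psi)^2-16\theta^2c_n^2\big)\le0 .\qedhere
\]
\end{proof}

A $k$-block is \emph{active} if it contains more than $2^k$ sites that are $2dk$-coarse. An inactive block stays inactive under refinement, and its potential is then no longer needed.

\begin{lemma}\label{lem:inactive}
If the $k$-block $Q$ is inactive in $X$ and if $X'$ refines $X$, then for all $f\in\cT_k$,
\[
\sum_{n\in Q}\big|\mu_n'(f)-\mu_n(f)\big|\le CL_k^{\frac{d-1}2}.
\]
\end{lemma}

\begin{proof}
The $2dk$-coarse sites contribute at most $2^k\le L_k^{(d-1)/2}$. At any other site, $\mu_n$ and $\mu_n'$ are carried by the box $R_n$, of diameter at most $\sqrt d\,L_k^{-d}$. Such a site contributes at most $CL_k^{-d}/w_k$, and it contributes only if its cell is cut by $f$. By Lemma~\ref{lem:geom}, the total over these sites is at most $CL_k^{-1}/w_k\le CL_k^{(d-1)/2}$.
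\end{proof}

\subsection{The random walk}

The covariance of the walk is provided by the following variant of the theorem on universal vector colorings of Bansal and Garg~\cite{BG}. A proof is included in Appendix~\ref{app:cov}.

\begin{lemma}\label{lem:cov}
Let $V\subset\R^p$ be a subspace of dimension at least $3p/4$. There is a symmetric matrix $U$ with range in $V$ such that $0\preceq U\preceq\mathrm{Id}$, $\Tr U\ge p/2$ and $U\preceq4\diag U$.
\end{lemma}

To measure the progress of the walk, we attach to a periodic $m$-state $X$ the average $Y_m(X)$, over a period, of the numbers $dm-q_n-s_n^2$. These numbers are positive at the $m$-coarse sites and vanish elsewhere, so that
\begin{equation}\label{eq:Y}
0\le Y_m(X)\le dm\,D_m(X).
\end{equation}
The duration of a step will be $\tau_m:=2^{-dm}$.

\begin{proposition}\label{prop:step}
Let $m\ge1$, $\delta>0$ and $\ell=4^a$, with $a\ge k_0$ an integer and $\ell\ge2^m$. Let $X$ be an $\ell$-periodic $m$-state. Assume that some of the levels $k\in(k_0,a]$, and no others, are open, with $\ell$-periodic reference states. Then there is a finite chain $X=X_0,X_1,\dots,X_T=X'$ of $\ell$-periodic $m$-states, each refining the previous one, with the following properties.
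\begin{enumerate}
\item\label{s:prog} Either $D_m(X')<32\cdot2^{-m}$, or $Y_m(X')\le Y_m(X)-\tau_mD_m(X')/2$.
\item\label{s:small} If a block $Q$ of an open level is active in $X_{t-1}$, then $\Phi_Q(X_t)\le\Phi_Q(X)+\delta$.
\item\label{s:large} If $K$ is curved, then for all $k>a$ and $f\in\cT_k$,
\[
|\mu_{X'}(f)-\mu_X(f)|\le C\,2^{-m/2}\sqrt k\,L_k^{\frac{d-1}2}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We work in the cube $\{0,\dots,\ell-1\}^d$, which has $N:=\ell^d$ sites and is a union of $k$-blocks for each open level $k$. All changes are repeated periodically. Let $T$ be a large integer, $\gamma:=(\tau_m/T)^{1/2}$ and $\beta:=\gamma\sqrt N$. We assume $T$ so large that $|s_n|\le1-\beta$ for all $n$ in $X$. The walk will preserve this inequality. In this proof, the constants in $O(\cdot)$ may depend on everything but $T$ and $t$.

\smallskip
\emph{Definition of the walk.} Given $X_t$, let $I$ be its set of $m$-coarse sites in the cube. If $|I|<32\cdot2^{-m}N$, we put $X_{t+1}:=X_t$ and say that the walk has stopped. Otherwise, let $V\subset\R^I$ be the space of vectors orthogonal to $(s_n)_{n\in I}$ and to the gradients $(\partial_n\Phi_Q(X_t))_{n\in I}$ of all the active blocks $Q$ of open levels in the cube.

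Let us count these constraints. If $2dk\le m$, an active $k$-block contains more than $2^k$ sites of $I$, so there are at most $2^{-k}|I|$ of them. If $2dk>m$, we bound their number by the total number $2^{-2dk}N$ of $k$-blocks. As $k_0\ge6$ and $|I|\ge32\cdot2^{-m}N\ge32$, the codimension of $V$ is at most
\[
1+\sum_{k>k_0}2^{-k}|I|+\sum_{2dk>m}2^{-2dk}N\le\frac{|I|}8+\frac{|I|}{16}+2\cdot2^{-m}N\le\frac{|I|}4 .
\]
Let $U$ be given by Lemma~\ref{lem:cov}, with eigenvalues $\lambda_i$ and orthonormal eigenvectors $e_i$. With fresh independent uniform signs $\epsilon_i$, we set $v:=\sum_i\epsilon_i\sqrt{\lambda_i}\,e_i$. Then $v\in V$ and, conditionally on the past, for every $H\in\R^I$,
\begin{equation}\label{eq:v}
|v|^2=\Tr U\in\big[|I|/2,N\big],\qquad\mathbb E[vv^{\mathsf T}]=U,\qquad\mathbb E[e^{v\cdot H}]\le e^{H\cdot UH/2}\le e^{|H|^2/2}.
\end{equation}
We first make a \emph{move}: for $n\in I$, we replace $s_n$ by $s_n+\gamma v_n$, which lies in $[-1,1]$. We then make a \emph{rounding} at each site where now $\pm s_n>1-\beta$, by replacing $(R_n,s_n)$ with $(R_n^\pm,0)$. This defines $X_{t+1}$. By~\eqref{eq:law}, a rounding changes $\mu_n$ by a multiple of $h_n$ with coefficient at most $\beta$ in absolute value. It also increases $q_n$ by $1$, so there are at most $dmN$ roundings in the cube during the whole walk.

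\smallskip
\emph{Point~\ref{s:prog}.} Since $v$ is orthogonal to $(s_n)_{n\in I}$, a move increases $\sum_n(q_n+s_n^2)$ by $\gamma^2|v|^2\ge\gamma^2|I|/2$. A rounding does not decrease this sum. Moreover, $|I|\ge ND_m(X')$ at all times. If the walk has stopped, the first alternative holds. If not, summing over the $T$ moves gives the second one. Thus point~\ref{s:prog} holds for every outcome.

\smallskip
\emph{Point~\ref{s:small}.} The potential $\Phi_Q$ is a fixed smooth function of finitely many numbers $\mu_n(f)\in[0,1]$. Hence all the roundings together change it by $O(\gamma)$. As long as $Q$ is active, $v$ is orthogonal to its gradient, and a move changes $\Phi_Q$ by
\[
\frac{\gamma^2}2\,v\cdot\nabla^2\Phi_Q(X_t)\,v+O(\gamma^3).
\]
The first term is $O(\gamma^2)$, and its conditional mean is non-positive by~\eqref{eq:v} and Lemma~\ref{lem:hess}. Since $T\gamma^3=O(\gamma)$, we obtain $\Phi_Q(X_t)-\Phi_Q(X)\le M_t+O(\gamma)$ whenever $Q$ is active in $X_{t-1}$, where $M$ is a centered martingale with increments $O(\gamma^2)$. We have $\mathbb E[M_T^2]=O(T\gamma^4)=O(\gamma^2)$, and there are finitely many blocks of open levels modulo $\ell\Z^d$. By Doob's inequality, point~\ref{s:small} holds with probability tending to $1$ as $T\to\infty$.

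\smallskip
\emph{Point~\ref{s:large}.} Let $k>a$ and $f\in\cT_k$. A move changes $\mu_{X_t}(f)$ by $\gamma\,v\cdot H$, where $H=(H_n(f))_{n\in I}$ is the vector of Lemma~\ref{lem:var} for the state $X_t$. At all times, $|H|^2\le W_k:=C2^{(d-1)m}L_k^{d-1}$. By~\eqref{eq:v}, the total change $Z_f$ due to the moves satisfies $\mathbb E[e^{\lambda Z_f}]\le e^{\lambda^2\tau_mW_k/2}$ for all $\lambda\in\R$. Hence
\[
\mathbb P\big[|Z_f|>\sqrt{2y\,\tau_mW_k}\big]\le2e^{-y}\qquad\text{for all }y>0 .
\]
The variable $Z_f$ depends only on the class of $f$ modulo $\ell\Z^d$. Since $\ell\le L_k$, there are at most $L_k^{C_2}$ such classes, with $C_2=C_2(K)$. We take $y=(C_2+1)\log L_k$. With probability at least $1-\sum_{k>a}2L_k^{-1}\ge1/2$, we then have $|Z_f|\le C\sqrt{k\tau_mW_k}$ for all $k>a$ and all $f\in\cT_k$. The roundings change $\mu_{X_t}(f)$ by at most $dmN\beta\sqrt{W_k}$ in total. This is less than $\sqrt{\tau_mW_k}$ for $T$ large, uniformly in $k$ and $f$. Finally, $\tau_mW_k=C2^{-m}L_k^{d-1}$.

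For $T$ large, some outcome of the walk thus has the three properties.
\end{proof}

\subsection{Iterating the steps}

We call \emph{step} an application of Proposition~\ref{prop:step}. In a sequence of steps, each step starts from the final state of the previous one, the $j$-th step uses $\delta=2^{-j}$, and a level that has been opened stays open. The first corollary bounds the total effect of all the steps that follow the opening of a level.

\begin{corollary}\label{cor:future}
Suppose that, in a sequence of steps, the level $k$ is opened with the current state $X^0$ as reference, and with a parameter $\theta$ such that
\begin{equation}\label{eq:theta}
\theta^2\sum_{n\in\Z^d}\mu_n^0(f)\big(1-\mu_n^0(f)\big)\le Ck\qquad\text{for all }f\in\cT_k .
\end{equation}
Then every later state $X$ satisfies
\[
|\mu_X(f)-\mu_{X^0}(f)|\le C\Big(\frac k\theta+L_k^{\frac{d-1}2}\Big)\qquad\text{for all }f\in\cT_k .
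\]
\end{corollary}

\begin{proof}
Let $Q$ be one of the at most $C$ $k$-blocks having a cell that meets the support of $f$. By~\eqref{eq:theta}, we have $\Phi_Q(X^0)\le2L_k^Ce^{Ck}\le e^{Ck}$. Concatenate the chains leading from $X^0$ to $X$. Let $X^*$ be the first state in which $Q$ is inactive, or $X^*:=X$ if there is none. Point~\ref{s:small} of Proposition~\ref{prop:step} gives $\Phi_Q(X^*)\le\Phi_Q(X^0)+1$. The second term of each exponent in~\eqref{eq:pot} is non-negative, so that
\[
\theta\,\Big|\sum_{n\in Q}\big(\mu_n^*(f)-\mu_n^0(f)\big)\Big|\le\log\Phi_Q(X^*)\le Ck .
\]
The change between $X^*$ and $X$ is bounded by Lemma~\ref{lem:inactive}. It remains to sum over $Q$.
\end{proof}

We group the steps into stages. \emph{Stage $m$} consists of steps with parameter $m$, and it ends with the first one after which $D_m<32\cdot2^{-m}$. Stage $m+1$ then begins. The second corollary bounds the length of a stage, whatever the periods that are used.

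\begin{corollary}\label{cor:length}
Stage $m$ has at most $Cm^22^{dm}$ steps.
\end{corollary}

\begin{proof}
Consider a step from $X$ to $X'$ that does not end the stage. By point~\ref{s:prog} of Proposition~\ref{prop:step} and by~\eqref{eq:Y},
\[
Y_m(X)\ge\Big(1+\frac{\tau_m}{2dm}\Big)Y_m(X')\qquad\text{and}\qquad Y_m(X)\ge\tau_m2^{-m}.
\]
At the beginning of the stage, $Y_m\le dm$. If there are $p$ such steps, then $(1+\tau_m/(2dm))^{p-1}\le dm2^m/\tau_m$, which gives $p\le Cm^22^{dm}$.
\end{proof}

\section{Discrepancy bounds}\label{sec:bounds}

\subsection{The case of curved bodies}

We now prove the main result. The period increases at each step, and the levels lying between two consecutive periods are opened just after the step that is critical for them.

\begin{theorem}\label{thm:curved}
Assume that $K$ is curved and let $\varepsilon>0$. There is a set $\Lambda=\{n+\xi_n\mid n\in\Z^d\}$, with $|\xi_n|\le\varepsilon$, that satisfies~\eqref{eq:main} for every $0<\eta<1/(2d)$. The constant $C_\eta$ depends on $\eta$, $\varepsilon$ and $K$.
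\end{theorem}

\begin{proof}
\emph{Construction.} Fix $m_0\ge1$ with $\sqrt d\,2^{-m_0}\le\varepsilon$. Let $X^{(0)}$ be the $m_0$-state given by $R_n=n+[0,2^{-m_0})^d$ and $s_n=0$. Fix a large integer $a_0\ge\max(k_0,m_0+1)$ and define
\[
\ell_j:=4^{a_j},\qquad a_{j+1}:=\ell_j^{\,4d+1}\qquad(j\ge0).
\]
Starting from $X^{(0)}$, we run the stages $m_0+1,m_0+2,\dots$ Step $j\ge1$ uses the period $\ell_j$ and leads from $X^{(j-1)}$ to $X^{(j)}$. We denote by $m_j$ the stage to which it belongs. Just after step $j$, we open all the levels $k\in(a_j,a_{j+1}]$, with the reference state $X^{(j)}$ and the parameter
\[
\theta_k:=\big(k\,2^{m_j}L_k^{1-d}\big)^{1/2}.
\]
Since $m_j\le m_0+j$, we have $2^{m_j}\le\ell_{j-1}$. Consequently,
\begin{equation}\label{eq:gap}
k>\ell_{j-1}^{\,4d+1}\ge2^{m_j}\ell_{j-1}^{\,4d}\qquad\text{for all }k>a_j .
\end{equation}
In particular, $\theta_k^2\le k^24^{-k}\le1/64$. During step $j$, the open levels are those in $(a_1,a_j]$, and their reference states have periods dividing $\ell_j$. Hence Proposition~\ref{prop:step} applies at each step. By the definition of the stages, and since $X^{(0)}$ has no $m_0$-coarse site,
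\begin{equation}\label{eq:dens}
D_{m_j-1}(X^{(j-1)})\le64\cdot2^{-m_j}\qquad\text{for all }j\ge1 .
\end{equation}

We fix $j\ge1$, $k\in(a_j,a_{j+1}]$ and $f\in\cT_k$, and we put $b_k:=2^{-m_j/2}\sqrt k$, which is at least $1$ by~\eqref{eq:gap}. We claim that
\begin{equation}\label{eq:claim}
\Big|\mu_{X^{(J)}}(f)-\int f\Big|\le Cb_kL_k^{\frac{d-1}2}\qquad\text{for all }J\ge j .
\end{equation}

\smallskip
\emph{The steps before $j$.} The density of $\mu_{X^{(j-1)}}$ is $\ell_{j-1}$-periodic, has mean $1$, and is bounded by $2^{dm_j}\le\ell_{j-1}^d$. Lemma~\ref{lem:mean} and~\eqref{eq:gap} yield
\begin{equation}\label{eq:past}
\Big|\mu_{X^{(j-1)}}(f)-\int f\Big|\le C\ell_{j-1}^{\,2d}L_k^{\frac{d-1}2}\le Cb_kL_k^{\frac{d-1}2}.
\end{equation}

\smallskip
\emph{Step $j$.} Since $k>a_j$, point~\ref{s:large} of Proposition~\ref{prop:step} gives
\begin{equation}\label{eq:present}
\big|\mu_{X^{(j)}}(f)-\mu_{X^{(j-1)}}(f)\big|\le Cb_kL_k^{\frac{d-1}2}.
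\end{equation}

\smallskip
\emph{The steps after $j$.} We check the assumption~\eqref{eq:theta} for $X^0=X^{(j)}$. As $X^{(j)}$ refines $X^{(j-1)}$, the sum in~\eqref{eq:theta} is at most the number of boxes of $X^{(j-1)}$ that are cut by $f$. We count these boxes with point~\ref{g:cut} of Lemma~\ref{lem:geom}, distinguishing two cases.

If the site is $(m_j-1)$-coarse in $X^{(j-1)}$, its whole cell lies in a shell $S_f(t)$ with $t\le C$. The number of such sites is thus at most $\int_{S_f(t)}\varphi$, where $\varphi$ is the indicator function of the union of the $(m_j-1)$-coarse cells. The function $\varphi$ is $\ell_{j-1}$-periodic, and its mean is bounded by~\eqref{eq:dens}.

Otherwise, the box lies in a shell $S_f(t')$ with $t'\le w_k+C2^{-m_j}$, and it has mass $1$ for $\mu_{X^{(j-1)}}$. The number of such boxes is thus at most $\mu_{X^{(j-1)}}(S_f(t'))$.

Applying Lemma~\ref{lem:mean} to both shells, we find that the number of cut boxes is at most
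\[
C(2^{-m_j}+w_k)L_k^{d-1}+C\ell_{j-1}^{\,2d}L_k^{\frac{d-1}2}\le C2^{-m_j}L_k^{d-1}=\frac{Ck}{\theta_k^2}.
\]
Here we used $1/w_k=L_k^{(d-1)/2}\ge k$ and~\eqref{eq:gap}. Therefore Corollary~\ref{cor:future} applies. Since $k/\theta_k=b_kL_k^{(d-1)/2}$ and $b_k\ge1$, it gives
\begin{equation}\label{eq:future}
\big|\mu_{X^{(J)}}(f)-\mu_{X^{(j)}}(f)\big|\le Cb_kL_k^{\frac{d-1}2}\qquad\text{for all }J\ge j .
\end{equation}
Adding~\eqref{eq:past}, \eqref{eq:present} and~\eqref{eq:future}, we obtain~\eqref{eq:claim}.

\smallskip
\emph{Conclusion.} By Corollary~\ref{cor:length},
\begin{equation}\label{eq:jm}
j\le\sum_{m\le m_j}Cm^22^{dm}\le Cm_j^22^{dm_j}.
\end{equation}
In particular $m_j\to\infty$, and~\eqref{eq:dens} shows that $D_m(X^{(J)})\to0$ for every $m$. We apply Lemma~\ref{lem:limit} with $\sigma=2^{-m_0}$ and $k_1=a_1$. It provides a set $\Lambda=\{n+\xi_n\}$, with $|\xi_n|\le\varepsilon$, such that
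\[
\Delta_\Lambda(r)\le C\,2^{-m_j/2}\,r^{\frac{d-1}2}\sqrt{\log r}\qquad\text{for all }j\ge1\text{ and }r\in(\ell_j,\ell_{j+1}].
\]
By~\eqref{eq:jm}, we have $2^{-m_j/2}\le C_\eta j^{-\eta}$ for every $0<\eta<1/(2d)$. If $a_0$ is large enough, then $\log\log\ell_{j+1}\le\ell_j$ for all $j$. Hence $\log^*r\le\log^*\ell_0+2(j+1)$ for $r\le\ell_{j+1}$. This proves~\eqref{eq:main} for $r>\ell_1$. For $r\le\ell_1$, the discrepancy is bounded because $\Lambda$ has one point in each cell.
\end{proof}

\subsection{The case of general convex bodies}

Without curvature, the Fourier estimates are not available. We can still start from the Lebesgue measure and open all the levels at once.

\begin{theorem}\label{thm:general}
For every convex body $K$ containing the origin in its interior, there is a set $\Lambda=\{n+\xi_n\mid n\in\Z^d\}$, with $\xi_n\in[0,1]^d$, such that $\Delta_\Lambda(r)\le Cr^{(d-1)/2}\sqrt{\log r}$ for all $r\ge2$.
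\end{theorem}

\begin{proof}
Let $X^0$ be the state in which each $R_n$ is the cell of $n$ and $s_n=0$, so that $\mu_{X^0}$ is the Lebesgue measure. Fix an integer $a>k_0$. We open all the levels $k\in(k_0,a]$, with the reference state $X^0$ and $\theta_k:=(kL_k^{1-d})^{1/2}\le1/8$. Condition~\eqref{eq:theta} holds because a function of $\cT_k$ cuts at most $CL_k^{d-1}$ cells. We then run the stages $1,\dots,a$, using the period $4^a$ at every step. By Corollaries~\ref{cor:future} and~\ref{cor:length}, this ends with a periodic state $X^a$ such that $D_a(X^a)<32\cdot2^{-a}$ and
\[
\Big|\mu_{X^a}(f)-\int f\Big|\le C\sqrt k\,L_k^{\frac{d-1}2}\qquad\text{for all }k\in(k_0,a]\text{ and }f\in\cT_k .
\]
Lemma~\ref{lem:limit}, applied to the sequence $(X^a)_a$ with $\sigma=1$, gives the bound for $r>L_{k_0}$. For smaller radii the discrepancy is bounded.
\end{proof}

\section{Generalization to stationary point processes}\label{sec:stat}

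The bound~\eqref{eq:main} is invariant under rigid motions. It therefore passes to a random configuration by averaging.

\begin{theorem}\label{thm:stat}
If $K$ is curved, there is a simple point process of unit intensity, invariant under translations and rotations, that satisfies~\eqref{eq:main} almost surely, with deterministic constants.
\end{theorem}

\begin{proof}
Let $\Lambda$ be given by Theorem~\ref{thm:curved} with $\varepsilon=1/4$, so that its points are $1/2$-separated. Let $\Omega$ be the closure, in the vague topology, of the counting measures of the images of $\Lambda$ under translations and rotations. It is a compact set of $1/2$-separated configurations.

Denote by $\Psi(r)$ the right-hand side of~\eqref{eq:main}. Let $\omega\in\Omega$ be the limit of such images $\omega_i$. For $r'>r\ge2$, put $B:=x+rOK$ and $B':=x+r'OK$. The set $B$ is compact and lies in the interior of $B'$, so that
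\[
|B|-\Psi(r)\le\limsup_i\omega_i(B)\le\omega(B)\le\liminf_i\omega_i(B')\le|B'|+\Psi(r').
\]
Since $\log^*$ is non-decreasing, $\limsup_{r'\downarrow r}\Psi(r')\le\Psi(r)$. Hence every $\omega\in\Omega$ satisfies~\eqref{eq:main}.

Now translate $\Lambda$ by a uniform point of $B(0,t)$ and apply an independent uniform rotation. As $t\to\infty$, any weak limit point of the resulting laws is an invariant probability measure on $\Omega$. Its intensity is $1$ by~\eqref{eq:main}.
\end{proof}

\section{Results related to the Poisson summation formula}\label{sec:poisson}

In this section we assume that $K$ is curved, and we prove Lemmas~\ref{lem:mean} and~\ref{lem:var}. Both rest on the next lemma, whose first inequality is Kendall's estimate~\cite{Ken} for the lattice $\ell\Z^d$.

\begin{lemma}\label{lem:kendall}
Let $g$ be a function $f\in\cT_k$ or the indicator function of one of its shells. For an integer $\ell\ge1$, let $G:=\sum_{z\in\ell\Z^d}g(\cdot+z)$, seen on the torus $\mathbb T:=\R^d/\ell\Z^d$, and let $\bar G:=\ell^{-d}\int g$ be its mean. Then, for all $e\in\R^d$ with $0<|e|\le1$,
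\[
\int_{\mathbb T}|G-\bar G|^2\le C\ell L_k^{d-1},\qquad\int_{\mathbb T}|G(y+e)-G(y)|^2dy\le C|e|L_k^{d-1}.
\]
\end{lemma}

\begin{proof}
The function $g$ is an average or a difference of indicator functions of bodies $x+tOK$ with $t\le3L_k$. By~\eqref{eq:curved} and scaling, $|\mathcal F[g](\xi)|^2\le CL_k^{d-1}|\xi|^{-d-1}$. The Poisson summation formula, in its $L^2$ form, says that the Fourier coefficients of $G$ are the numbers $\ell^{-d}\mathcal F[g](n/\ell)$, $n\in\Z^d$. By Parseval's identity,
\[
\int_{\mathbb T}|G-\bar G|^2=\ell^{-d}\sum_{n\ne0}|\mathcal F[g](n/\ell)|^2\le C\ell L_k^{d-1}\sum_{n\ne0}|n|^{-d-1}\le C\ell L_k^{d-1}.
\]
For the second inequality, the term of index $n$ is multiplied by $|e^{2\pi in\cdot e/\ell}-1|^2\le C\min(1,\alpha^2|n|^2)$, where $\alpha:=|e|/\ell\le1$. We conclude with
\[
\sum_{0<|n|\le1/\alpha}\alpha^2|n|^{1-d}+\sum_{|n|>1/\alpha}|n|^{-d-1}\le C\alpha .\qedhere
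\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:mean}]
By periodicity, $\int\varphi g-\bar\varphi\int g=\int_{\mathbb T}\varphi\,(G-\bar G)$. The $L^2(\mathbb T)$ norm of $\varphi$ is at most $\ell^{d/2}\|\varphi\|_\infty$. The result follows from the Cauchy--Schwarz inequality and the first bound of Lemma~\ref{lem:kendall}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:var}]
Let $G$ be the periodization of $f$. Since the state is $\ell$-periodic, $H_n(f)=h_n(G)$. If $q_n=q$, then $R_n^+=R_n^-+e_q$, where the vector $e_q$ depends only on $q$ and $|e_q|\le2^{-q/d}$. The box $R_n^-$ has volume $2^{-q-1}$, so Jensen's inequality gives
\[
H_n(f)^2=\Big(\frac12\int\big(G(y+e_q)-G(y)\big)\,du_{R_n^-}(y)\Big)^2\le2^q\int_{R_n^-}|G(y+e_q)-G(y)|^2dy .
\]
The boxes $R_n^-$, $n\in\{0,\dots,\ell-1\}^d$, are disjoint in $\mathbb T$. By the second bound of Lemma~\ref{lem:kendall}, the sites of depth $q$ contribute at most $C2^{q(1-1/d)}L_k^{d-1}$. Summing this geometric series over $q<dm$ completes the proof.
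\end{proof}

\appendix
\section{Results related to the covariance of the walk}\label{app:cov}

The argument below is the duality argument of~\cite{BG}, written with the minimax theorem.

\begin{proof}[Proof of Lemma~\ref{lem:cov}]
Let $\mathcal U$ be the set of symmetric matrices $U$ with range in $V$ such that $0\preceq U\preceq\mathrm{Id}$ and $\Tr U\ge p/2$. Let $\mathcal A$ be the set of positive semi-definite matrices of trace $1$. Both sets are convex and compact.

Fix $A\in\mathcal A$ and put $E:=\diag A$. The rows and columns of $A$ with a zero diagonal entry vanish. On the other coordinates, $E^{-1/2}AE^{-1/2}$ is positive semi-definite with trace at most $p$, so it has at most $p/4$ eigenvalues larger than $4$. Hence the quadratic form of $4E-A$ is non-negative on a subspace of $\R^p$ of codimension at most $p/4$. The intersection of this subspace with $V$ has dimension at least $p/2$. The orthogonal projection $U$ onto this intersection belongs to $\mathcal U$ and satisfies
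\[
\Tr\big(A(4\diag U-U)\big)=\Tr\big(U(4E-A)\big)\ge0 .
\]
The left-hand side is bilinear in $(A,U)$. By the minimax theorem, there is one $U\in\mathcal U$ for which it is non-negative for all $A\in\mathcal A$. This means that $U\preceq4\diag U$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDG} N. Bansal, D. Dadush and S. Garg. An algorithm for Koml\'os conjecture matching Banaszczyk's bound. \emph{SIAM J. Comput.} 48 (2019), 534--553.

\bibitem{BG} N. Bansal and S. Garg. Algorithmic discrepancy beyond partial coloring. In \emph{Proceedings of STOC 2017}. arXiv:1611.01805.

\bibitem{Beck} J. Beck. Irregularities of distribution. I. \emph{Acta Math.} 159 (1987), 1--49.

\bibitem{BC} J. Beck and W. W. L. Chen. \emph{Irregularities of Distribution}. Cambridge University Press, 1987.

\bibitem{BF} J. Beck and T. Fiala. ``Integer-making'' theorems. \emph{Discrete Appl. Math.} 3 (1981), 1--8.

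\bibitem{Blo} T. F. Bloom. Erd\H{o}s problems. \url{https://www.erdosproblems.com}.

\bibitem{BBT} R. Bramati, L. Brandolini and G. Travaglini. Jittered sampling and probability measures. arXiv:2607.22819, 2026.

\bibitem{CT} W. W. L. Chen and G. Travaglini. Deterministic and probabilistic discrepancies. \emph{Ark. Mat.} 47 (2009), 273--293.

\bibitem{Erd} P. Erd\H{o}s. Problems and results on diophantine approximations. \emph{Compositio Math.} 16 (1964), 52--65.

\bibitem{Her} C. S. Herz. Fourier transforms related to convex sets. \emph{Ann. of Math.} 75 (1962), 81--92.

\bibitem{Hla} E. Hlawka. \"Uber Integrale auf konvexen K\"orpern. I. \emph{Monatsh. Math.} 54 (1950), 1--36.

\bibitem{Ken} D. G. Kendall. On the number of lattice points inside a random oval. \emph{Quart. J. Math.} 19 (1948), 1--26.

\bibitem{LRR} A. Levy, H. Ramadas and T. Rothvoss. Deterministic discrepancy minimization via the multiplicative weight update method. In \emph{Proceedings of IPCO 2017}.

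\bibitem{LM} S. Lovett and R. Meka. Constructive discrepancy minimization by walking on the edges. \emph{SIAM J. Comput.} 44 (2015), 1573--1582.

\bibitem{Mas} G. Mastrilli. Asymptotic fluctuations of smooth linear statistics of independently perturbed lattices. arXiv preprint, 2025.

\bibitem{Mat} J. Matou\v{s}ek. \emph{Geometric Discrepancy}. Springer, 1999.

\bibitem{Mon} H. L. Montgomery. \emph{Ten Lectures on the Interface between Analytic Number Theory and Harmonic Analysis}. American Mathematical Society, 1994.

\bibitem{Sch} W. M. Schmidt. Irregularities of distribution. IV. \emph{Invent. Math.} 7 (1969), 55--82.

\bibitem{TS} S. Torquato and F. H. Stillinger. Local density fluctuations, hyperuniformity, and order metrics. \emph{Phys. Rev. E} 68 (2003), 041113.

\bibitem{Yak} O. Yakir. Fluctuations of linear statistics for Gaussian perturbations of the lattice $\Z^d$. \emph{J. Stat. Phys.} 182 (2021).

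\end{thebibliography}

\end{document}
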